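# Lattès maps lie in the interior of the bifurcation locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lattès endomorphism of $\mathbb P^k$, in every dimension $k\ge2$ and every degree $d\ge2$, has a neighbourhood consisting of bifurcation parameters. The same holds inside any holomorphic family through a Lattès map, provided one member of the family has no preperiodic critical component.

## 1. Introduction

Let $k,d\ge2$, and let $\mathrm{End}_d$ be the space of holomorphic endomorphisms of $\mathbb P^k$ of degree $d$. The *bifurcation locus* of a holomorphic family is the support of $dd^c$ of the sum of the Lyapunov exponents of the equilibrium measure [BBD].

On $\mathbb P^1$ this locus is always nowhere dense. In higher dimension it can have interior points, as shown by Bianchi and Taflin [BT] in a special family and by Dujardin [Du] in $\mathrm{End}_d$. Further open sets of bifurcations were constructed in [T, GTV, GT], near specially designed maps.

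For a prescribed Lattès map, the best previous results known to me are the following.

* Berteloot, Bianchi and Dupont [BBD] proved that a stable family containing a Lattès map consists of Lattès maps.
* Berteloot and Bianchi [BB] proved that the bifurcation locus has full Hausdorff dimension near an isolated Lattès map.
* Dujardin [Du, Conjecture 5.7] conjectured that every Lattès map of $\mathbb P^2$ lies in the *closure of the interior* of the bifurcation locus. Biebler [Bi] proved this when the degree exceeds a non-explicit bound depending on the torus.

**Theorem A.** *For all $k,d\ge2$, every Lattès map of $\mathbb P^k$ of degree $d$ lies in the interior of the bifurcation locus of $\mathrm{End}_d$.*

This proves Dujardin's conjecture. It removes the restrictions on degree and dimension from Biebler's theorem, and replaces "closure of the interior" by "interior".

We prove a more general statement. Let $PC_n(f)$ be the set of critical values of $f^n$, and let $PC(f)=\bigcup_n PC_n(f)$. Call $f$ *critically wandering* if no irreducible component of its critical set is preperiodic. Equivalently, no $PC_n(f)$ contains a periodic hypersurface.

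**Theorem B.** *Let $(f_s)_{s\in\Omega}$ be a holomorphic family in $\mathrm{End}_d$ over a connected complex manifold. Suppose that $f_{s_0}$ is a Lattès map and that some member of the family is critically wandering. Then $s_0$ lies in the interior of the bifurcation locus of the family.*

By Fakhruddin [F, Theorem 1.2], a very general $f\in\mathrm{End}_d$ has no periodic irreducible subvariety other than points and $\mathbb P^k$. So Theorem B implies Theorem A.

Theorem B also applies to one-parameter families. Its last hypothesis cannot be dropped. The $k$-th symmetric powers of the rational maps $g$ of degree $d$ form a family containing Lattès maps. Its Lyapunov sum is $k$ times the exponent of $g$, so its bifurcation locus is nowhere dense.

We detect bifurcations by the following criterion, where $J(f)$ is the support of the equilibrium measure.

**Misiurewicz criterion** [BBD, Theorem 1.6]. *Let $p(s)\in J(f_s)$ be a repelling periodic point depending holomorphically on $s$ in a ball. If $p(s)\in PC_n(f_s)$ holds at $s_1$ but not identically, then $s_1$ is in the bifurcation locus.*

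**Method.** As in [Du, Bi], we make the postcritical set meet a hyperbolic set which behaves like a blender of Bonatti and Díaz [BoD]. The idea of correcting a drift of directions by choosing inverse branches is Biebler's. We use it through a recurrent family of discs, in the spirit of Moreira and Yoccoz [MY].

Biebler designs one perturbation, whereas we must treat all of them. Every non-trivial perturbation has poles when lifted to the torus (§4), and these poles supply the corrections (§5). A rescaling argument then produces a postcritical curve to which the corrections apply (§6).

## 2. Lattès maps

### 2.1. Mirrors

A map $L\in\mathrm{End}_d$ is *Lattès* if $L\circ\pi=\pi\circ D$, where $\pi:\mathbb C^k\to\mathbb C^k/\Gamma\simeq\mathbb P^k$ is the quotient by a discrete cocompact group of unitary affine maps, and $D$ is affine with linear part $\sqrt d$ times a unitary map. This is equivalent to being semiconjugate, by a finite map, to an affine map of a complex torus [BL, BD]. We have $D\Gamma D^{-1}\subset\Gamma$. Let $\Lambda$ be the translation lattice of $\Gamma$, and $G$ its finite group of linear parts.

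The quotient is smooth. By the Chevalley–Shephard–Todd theorem, each stabilizer $\Gamma_x$ is generated by complex reflections. In suitable local coordinates on $\mathbb P^k$ we have $\pi(x+z)=\sigma(z)$, where the basic invariants $\sigma_i$ are homogeneous of degrees $d_i$. Put $\delta_\tau=\mathrm{diag}(\tau^{d_i})$, so that $\sigma(\tau z)=\delta_\tau\sigma(z)$.

A *mirror* is the fixed hyperplane $M$ of a reflection in $\Gamma$. We write:

* $\vec M$ for its direction, and $\nu_M$ for a unit normal, the same for parallel mirrors;
* $e=e(M)\ge2$ for the order of its pointwise stabilizer;
* $M^\circ$ for the set of its points lying on no other mirror.

The union $\mathcal H$ of the mirrors is the critical set of $\pi$. Hence $D\mathcal H\subset\mathcal H$ and $PC(L)\subset P:=\pi(\mathcal H)$. Modulo $\Lambda$ there are finitely many non-empty intersections $F$ of mirrors, and $\Lambda\cap\vec F$ is a lattice in $\vec F$.

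Since $\mathbb P^k$ is simply connected, $\Gamma$ is generated by its stabilizers, hence by reflections. The $G$-invariant Hermitian forms inject into $H^2(\mathbb C^k/\Lambda,\mathbb R)^G=H^2(\mathbb P^k,\mathbb R)$, so $G$ is irreducible. As $k\ge2$, this gives:

**(M1)** For each mirror there is another which is neither parallel nor orthogonal to it.

The linear part of $D$ normalizes $G$, so by Schur's lemma it has a scalar power. The periodic points of $D$ are dense in $\mathbb C^k/\Lambda$. Replacing a family by an iterate changes neither its bifurcation locus nor its critically wandering members. After iterating and moving the origin, we may therefore assume from now on that
$$L(\pi(z))=\pi(az),\qquad a\in\mathbb C,\quad |a|>1,\quad 0\notin\mathcal H .$$

A point or a mirror is called *periodic* if it is periodic modulo $\Lambda$ under multiplication by $a$. Points of $\mathbb Q\Lambda$ are called *rational*. They are eventually periodic.

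**(M2)** For every mirror $M$ and all large $n$, the hyperplane $a^{-n}M$ is not a mirror, because $0\notin\mathcal H$. Then $a^{-n}M^\circ\cap\mathcal H=\emptyset$.

**(M3)** The mirror $a^nM$ is periodic for large $n$. A mirror is periodic if and only if it contains a periodic point, and then $e(aM)=e(M)$.

**(M4)** Rational points are dense in every intersection $F$ of mirrors. Indeed, $a^nF=a^mF+\lambda$ for some $n>m$ and $\lambda\in\Lambda$, and the contraction $z\mapsto a^{-n}(a^mz+\lambda)$ of $F$ has a rational fixed point.

### 2.2. Nearby Lattès maps

Let $E$ be the complex vector space of $\mathbb R$-linear maps of $\mathbb C^k$ that commute with $G$ and with $a$. For small $\xi\in E$ put $h=\mathrm{id}+\xi$. The group $h\Gamma h^{-1}$ consists of the maps $z\mapsto\vec\gamma z+h(\gamma(0))$, which are holomorphic in $(\xi,z)$.

The quotients form a smooth proper family, with local coordinates $(\xi,\sigma(z-hx))$. This family is trivial near $\xi=0$, since $\mathbb P^k$ is rigid. Composing also with automorphisms of $\mathbb P^k$, we get maps $h_t,\pi_t,L_t$ depending holomorphically on $t\in E\times\mathrm{PGL}_{k+1}$ near $(0,\mathrm{id})$, with $L_t(\pi_t(z))=\pi_t(az)$.

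Let $T\subset T_L\mathrm{End}_d$ be the image of the differential of $t\mapsto L_t$. Restrict $t$ to a submanifold on which this map is an embedding with tangent space $T$. Fix a complement $T'$ of $T$. In an affine chart of $\mathrm{End}_d$, every $f$ near $L$ can be written uniquely as
$$f=L_{t(f)}+f^\perp,\qquad f^\perp\in T',$$
with $t(f)$ holomorphic. Put $\varepsilon(f)=|f^\perp|$.

### 2.3. Normal forms

**Lemma 1.** *Let $p$ be periodic of period $n$, with basic invariants $\sigma$, and put $\alpha=a^n$. For $f$ near $L$ there are holomorphic maps $\chi_f:\mathbb C^k\to\mathbb P^k$, invertible near $0$, and polynomial automorphisms $N_f$ commuting with all $\delta_\tau$, such that*
$$f^n\circ\chi_f=\chi_f\circ N_f .$$
*They depend holomorphically on $f$. For $f=L_t$ we have $N_f=\delta_\alpha$ and $\chi_f(\sigma(z))=\pi_t(h_tp+z)$.*

*Proof.* Work in the chart $(x_1,\dots,x_k)$ given by the last formula, with $t=t(f)$. The local inverse $g_f$ of $f^n$ maps a small polydisc compactly into itself. The operator $\phi\mapsto\phi\circ g_f$ on bounded holomorphic functions is compact and holomorphic in $f$.

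For $f=L_t$ we have $g_f=\delta_{1/\alpha}$. The spectral subspace for $\alpha^{-m}$ is then the space $\mathcal P_m$ of polynomials of weight $m$, where $x_i$ has weight $d_i$. For $m\le\max d_i$, let $\mathcal P_m(f)$ be its continuation. Let $x_i'$ be the Riesz projection of $x_i$ to $\mathcal P_{d_i}(f)$.

A product of generalized eigenfunctions is a generalized eigenfunction for the product of the eigenvalues. So the monomials of weight $m$ in $x'$ lie in $\mathcal P_m(f)$, and by continuity they form a basis. In the coordinates $x'$, the map $g_f$ and its inverse $N_f$ therefore commute with all $\delta_\tau$. Extend this chart to $\mathbb C^k$ by the functional equation. ∎

We use the same $\chi_f$ for points congruent modulo $\Lambda$. The automorphisms commuting with all $\delta_\tau$ form a finite-dimensional Lie group, in which $\delta_\alpha^{-1}N_f=\mathrm{id}+O(\varepsilon(f))$. Hence
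$$\delta_\alpha^{-m}N_f^m\to\mathrm{id}\qquad\text{when } m\,\varepsilon(f)\to0. \tag{1}$$

For $p=0$ we have $\sigma=\mathrm{id}$, and we write $\Psi_f,A_f$ for $\chi_f,N_f$. Thus $A_f$ is linear, and
$$f\circ\Psi_f=\Psi_f\circ A_f,\qquad \Psi_{L_t}=\pi_t,\qquad A_f=a+O(\varepsilon(f)).$$
Since $\Psi_f=f^n\circ\Psi_f\circ A_f^{-n}$, the critical values of $\Psi_f$ on any bounded set lie in some $PC_n(f)$.

## 3. Reduction to a trapping statement

**Proposition 2.** *There are a neighbourhood $\mathcal U$ of $L$ and a compact set $K\subset\mathbb P^k\setminus P$ such that every critically wandering $f\in\mathcal U$ has a point of $PC(f)$ whose forward orbit stays in $K$.*

*Proof of Theorem B from Proposition 2.* Fix $l,m,n$, and consider the pairs $(f,Z)$ where $Z$ is an effective divisor of degree $l$ with $f^m(|Z|)\subset|Z|\subset PC_n(f)$. These are divisibility conditions on the equation of $Z$, so they are Zariski closed. Projecting, the maps that are not critically wandering form a countable union of algebraic subsets of $\mathrm{End}_d$. Hence critically wandering parameters are dense in $\Omega$.

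Give $\mathbb P^k\setminus P$ the flat metric induced by $\pi$, which $L$ expands by $|a|$. For $x\in K$, let $B(x)$ be the closed ball about $x$ of a small fixed radius. Shrinking $\mathcal U$, we obtain two properties.

* If $f_1\in\mathcal U$ and $x,f_1(x)\in K$, then every $f\in\mathcal U$ has a uniformly contracting inverse branch $B(f_1(x))\to B(x)$, holomorphic in $f$. For $f=f_1$ it sends $f_1(x)$ to $x$.
* Each $B(x)$ contains a repelling periodic point $p(f)\in J(f)$, holomorphic on $\mathcal U$.

For the second property, continue finitely many periodic points of $L$. Since $J(L)=\mathbb P^k$ and the equilibrium measure is continuous in $f$, the set $J(f)$ meets a fixed small neighbourhood of each of them. It is closed and backward invariant, so it contains their continuations.

Let $\Omega'$ be a ball about $s_0$ on which $f_s\in\mathcal U$, and let $s_1\in\Omega'$ be critically wandering. Choose $x_0\in PC_N(f_{s_1})$ whose orbit $(x_n)$ stays in $K$. Choose periodic points $p_n(s)\in B(x_n)$ as above, and pull them back along the orbit to points $y_n(s)\in B(x_0)$. The maps $y_n$ converge uniformly on $\Omega'$ to a holomorphic map $y$ with $y(s_1)=x_0$.

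The graph of $y$ meets the hypersurface $\{(s,x):x\in PC_N(f_s)\}$ at $s_1$. It does not meet it at $s_0$, because $B(x_0)\cap P=\emptyset$. By Hurwitz's theorem, the graphs of the $y_n$ meet it at parameters tending to $s_1$.

At these parameters $p_n(s)\in PC_{N+n}(f_s)$, a relation which fails at $s_0$. By the Misiurewicz criterion they are bifurcation parameters. The bifurcation locus is closed, so it contains $s_1$, and hence all of $\Omega'$. ∎

**Standing notation.** To prove Proposition 2, we study an arbitrary sequence of critically wandering maps $f_j\to L$, and we pass to subsequences freely. An index $j$ refers to $f_j$ or to $t(f_j)$, as in $\Psi_j,\pi_j,h_j$.

The maps $L_t$ are not critically wandering, so $\varepsilon_j=\varepsilon(f_j)>0$. We may assume that
$$f_j^\perp/\varepsilon_j\to\dot f\in T'\setminus\{0\}.$$
A dot denotes the derivative at $L$ in the direction $\dot f$. Any quantity $\Phi$ holomorphic in $f$ satisfies
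$$\Phi(f_j)=\Phi(L_{t(f_j)})+\varepsilon_j(\dot\Phi+o(1)).$$

## 4. The first variation has poles

Define a meromorphic vector field $Y$ on $\mathbb C^k$ by $\dot\Psi=d\pi\cdot Y$. Near a point of $M^\circ$, the map $\pi$ has the form $(u,y)\mapsto(u^e,y)$. So the poles of $Y$ lie in $\mathcal H$. Along $M$ they have order less than $e$, and the polar part is parallel to $\nu_M$.

Put
$$W_n(z)=Y(z)-a^nY(a^{-n}z)+na^{-1}\dot Az,$$
$$c_\lambda(z)=Y(z+\lambda)-Y(z)\qquad(\lambda\in\Lambda).$$
Differentiating $f^n\circ\Psi_f=\Psi_f\circ A_f^n$ shows that $d\pi(z)W_n(z)$ is the variation of $f^n$ at the point $\pi(a^{-n}z)$. So the vector field $W_n$ is invariant under $a^n\Gamma a^{-n}$, and obeys the same bounds on poles as $Y$.

Locally uniformly outside $a^{-n}\mathcal H$, we have $f_j^n\circ\pi_j=\pi_j\circ F_{j,n}$ with
$$F_{j,n}(z)=a^nz+\varepsilon_j\big(W_n(a^nz)+o(1)\big). \tag{2}$$
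The periodicity of $W_1$ gives
$$c_{a\lambda}(az)=a\,c_\lambda(z)-\dot A\lambda. \tag{3}$$

**Lemma 3.** *The normals of the mirrors along which some $c_\lambda$ has a pole span $\mathbb C^k$.*

*Proof.* Suppose $c_\lambda$ has a pole along $M$. By (M2), for large $n$ the fields $Y$ and $W_n$ have the same polar parts along $M$, along $M+\lambda$, and along all their images under $a^n\Gamma a^{-n}$. So $c_{\vec\gamma\lambda}$ has a pole along $\gamma M$ for every $\gamma$ in this group. The span in question is thus $G$-invariant. By irreducibility, it suffices to show that if all $c_\lambda$ are entire, then $\dot f\in T$.

The field
$$X(z):=W_1(az)=Y(az)-aY(z)+\dot Az$$
is $\Gamma$-invariant. Every class in $H^1(\Lambda,\mathcal O(\mathbb C^k))=H^1(\mathbb C^k/\Lambda,\mathcal O)$ is represented by constants. So there is an entire field $\Xi$ such that $Y-\Xi$ has constant periods.

Then $\Xi(az)-a\Xi(z)$ is entire with constant periods, hence affine. Comparing Taylor coefficients, $\Xi$ is affine. Thus the $c_\lambda$ are constant, and $\lambda\mapsto c_\lambda$ extends to an $\mathbb R$-linear map $c$.

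The field $Z=Y-c$ is $\Lambda$-periodic. The $\mathbb R$-linear map
$$c(az)-ac(z)+\dot Az=X(z)-Z(az)+aZ(z)$$
is periodic, hence zero. So $\dot A=0$, the map $c$ commutes with $a$, and $X(z)=Z(az)-aZ(z)$.

For $\gamma\in\Gamma$ we have $\gamma(az)\equiv a\gamma(z)$ modulo $\Lambda$. Hence $\gamma^*Z$ solves the same equation as $Z$, and $\gamma^*Z-Z$ commutes with $a$. This difference is the sum of an antilinear map and a meromorphic field regular at $0$. By Taylor expansion it is $\mathbb R$-linear, and being periodic it vanishes.

So $Z$ is $\Gamma$-invariant. Consequently the antilinear part $c''$ of $c$ commutes with $G$, and $c''\in E$.

The deformation of §2.2 in the direction $\xi=-c''$ satisfies the same equations, with a field whose periods are $c''(\lambda)$. Subtracting it changes $\dot f$ by an element of $T$ and reduces us to the case $c''=0$.

Now $d\pi\cdot Z$ is a holomorphic $\Gamma$-invariant section of $\pi^*T\mathbb P^k$. It equals $\zeta\circ\pi$ for a holomorphic vector field $\zeta$ on $\mathbb P^k$. Therefore $\dot f=\zeta\circ L-dL\cdot\zeta\in T$. ∎

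## 5. Curves with an irrational direction are trapped

Call $v\in\mathbb C^k$ *irrational* if $\mathbb Cv+\Lambda$ is dense. By duality for tori, the other vectors form a countable union of complex hyperplanes.

In this section $v$ is an irrational unit vector. Lines and flat discs have direction $v$, and distances to $\mathcal H$ are measured along these lines.

The vector $v$ is transverse to all mirrors. So there is $m_0$ such that each closed unit disc meets at most $m_0$ mirrors, each counted $e$ times. Fix $r_*>0$ such that each unit disc contains a closed disc of radius $2r_*$ at distance at least $r_*$ from $\mathcal H$.

**Lemma 4.** *Let $B$ be any open flat disc and $\omega\ne0$ a complex linear form. There are $n\ge1$ and a closed disc $B'\subset a^nB$ of radius $2r_*$, disjoint from $\mathcal H$, on which $\operatorname{Re}\omega(\partial_vW_n)<0$.*

*Proof.* Shrink $B$ so that it avoids $\mathcal H$. The functions $\phi_n=\omega(\partial_vW_n)$ satisfy
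$$\phi_{n+m}(z)=\phi_n(a^{-m}z)+\phi_m(z). \tag{4}$$
By periodicity, each $\phi_m$ is bounded outside any fixed-radius neighbourhood of $\mathcal H$.

Choose $\eta<1/(2m_0)$ so small that every unit ball in a mirror contains a point at distance more than $3\eta$ from all other mirrors. A *hole* is a component, within a line, of the $\eta$-neighbourhood of $\mathcal H$. A hole has diameter less than $1$, and contains at most $m_0$ poles of $\phi_n$, with multiplicity.

For a hole $U$, let $R_U\phi$ be the sum of the principal parts of $\phi$ in $U$, and put
$$\|\phi\|_U=\sup_{\operatorname{dist}(z,U)\ge1}\operatorname{dist}(z,U)\,|R_U\phi(z)|.$$
Cauchy's formula gives $\|\phi\|_U\le\sup_{\partial U}|\phi|$.

Place the origin of the line in $U$, and write $R_U\phi_n$ as a fraction with monic denominator of degree at most $m_0$ and roots in $U\cap\mathcal H$. Then $\|\phi_n\|_U$ is uniformly comparable to the norm of the numerator. In particular, $|R_U\phi_n|\le C(\eta')\|\phi_n\|_U$ at distance at least $\eta'$ from $U\cap\mathcal H$.

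Fix $m$ with $|a|^m>\max(3m_0,1/\eta)$. Let $C_1>0$ bound $|\phi_m|$ outside the holes.

*Step 1: some hole $U_0\subset a^{n_0}B$ has $\|\phi_{n_0}\|_{U_0}>C_1$.*

By Lemma 3, some $\omega(\partial_vc_\lambda)$ has a pole of order $q\ge2$ along a mirror $M$. Its leading coefficient is bounded below on an open subset of $M^\circ$. By (3), passing to $a^l\lambda$ and $a^lM$ dilates this open set by $a^l$ and multiplies the coefficient by $a^{ql}$.

For large $l$, one of the mirrors $a^lM$ and $a^lM+a^l\lambda$ therefore contains a non-empty open set $O'$ with the following property. Each $x\in O'$ lies on only one mirror and is the centre of a round hole $U$ with $\|\omega(\partial_vY)\|_U>C_1$.

By (M2) and the periodicity of $W_{l'}$, the same holds on $O'+a^{l'}\Lambda$ for some $l'$. As $v$ is irrational, every sufficiently large flat disc meets $O'+a^{l'}\Lambda$. Finally, $\phi_n$ and $\omega(\partial_vY)$ have the same principal parts in $a^nB$. This proves Step 1.

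*Step 2: the principal parts grow.*

Let $U$ be a hole. The at most $m_0$ holes $U'$ meeting $a^m(U\cap\mathcal H)$ lie in $a^mU$, and
$$(R_U\phi_n)\circ a^{-m}=\sum_{U'}R_{U'}(\phi_n\circ a^{-m}).$$
Hence
$$\|\phi_n\|_U\le|a|^{-m}\sum_{U'}\|\phi_n\circ a^{-m}\|_{U'}.$$
By (4), one of these holes satisfies $\|\phi_{n+m}\|_{U'}\ge3\|\phi_n\|_U-C_1$.

With $n_i=n_0+im$, we obtain holes $U_{i+1}\subset a^mU_i$ such that $s_i=\|\phi_{n_i}\|_{U_i}$ satisfies $s_{i+1}\ge2s_i$.

*Step 3: the regular parts grow no faster.*

Write $\phi_{n_i}=R_i+H_i$ on $\overline{U_i}$, with $R_i=R_{U_i}\phi_{n_i}$. Put $\mu_i=\sup_{\partial U_i}|\phi_{n_i}|$. The maximum principle gives $|H_i|\le\mu_i+Cs_i$.

The set $a^{-m}\partial U_{i+1}$ lies in $\overline{U_i}$, at distance at least $\eta|a|^{-m}$ from $\mathcal H$. So (4) gives $\mu_{i+1}\le\mu_i+C's_i+C_1$. Since $s_{i+1}\ge2s_i$, we get $\mu_i=O(s_i)$, and hence $|H_i|\le C_2s_i$.

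*Step 4: conclusion.*

Place the origin in $U_i$ and extract, so that the sets $U_i\cap\mathcal H$ converge and $R_i/s_i$ converges to a rational function $R\not\equiv0$. As $R(\infty)=0$, it has a pole. Near this pole choose a small closed disc $B_1$, avoiding the limit of $U_i\cap\mathcal H$, on which $\operatorname{Re}R<-C_2-2$. For large $i$ we have $B_1\subset U_i$ and $\operatorname{Re}\phi_{n_i}\le-s_i$ on $B_1$.

Fix $m'$ such that $a^{m'}B_1$ has radius at least $1$. In it choose $B'$ of radius $2r_*$, at distance at least $r_*$ from $\mathcal H$. By (4), $\operatorname{Re}\phi_{n_i+m'}\le-s_i+O(1)$ on $B'$. This is negative for large $i$. ∎

A *$\theta$-disc* is a curve
$$\{z+\zeta v+\psi(\zeta):|\zeta|<r_*\},$$
where $\psi$ is holomorphic with values in $v^\perp$, $\psi(0)=0$ and $|\psi'|\le\theta$.

**Proposition 5.** *There are $\theta>0$ and a compact set $K\subset\mathbb P^k\setminus P$ such that, for all large $j$ and every $\theta$-disc $\mathcal D$, some point of $\pi_j(\mathcal D)$ has its whole $f_j$-orbit in $K$.*

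*Proof.* By nested compactness, it suffices to find $\theta$ and $K$ such that the following holds for all large $j$.

> Every $\theta$-disc contains a compact set $\mathcal D_0$ for which there is $n\ge1$ such that $f_j^i(\pi_j\mathcal D_0)\subset K$ for $0\le i\le n$, and $f_j^n(\pi_j\mathcal D_0)$ contains the image under $\pi_j$ of a $\theta$-disc.

Suppose there are no such $\theta$ and $K$. Along a subsequence we find numbers $\theta_j\to0$ with $\varepsilon_j=o(\theta_j)$, compact sets $K_j$ exhausting $\mathbb P^k\setminus P$, and $\theta_j$-discs $(z_j,\psi_j)$ for which the statement fails. Translating by $h_j\Lambda$ and extracting, we assume $z_j\to z$ and $\psi_j'/\theta_j\to b$ locally uniformly.

By the maximum principle, either $|b|<1$ everywhere or $b$ is a constant unit vector. In the first case take any $\omega\ne0$. In the second take $\omega=\langle\cdot,b\rangle$. Apply Lemma 4 to the flat disc of centre $z$ and radius $r_*$.

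Let $\mathcal D_0$ be the part of the $j$-th disc with the same parameters $\zeta$ as $a^{-n}B'$. The discs $a^{-i}B'$, $0\le i\le n$, avoid $\mathcal H$. So the sets $f_j^i(\pi_j\mathcal D_0)$ lie in $K_j$ for large $j$.

By (2), $F_{j,n}(\mathcal D_0)$ contains a graph over a disc of radius $r_*$, with slope
$$\psi_j'+\varepsilon_j\big((\partial_vW_n)^\perp+o(1)\big).$$
Here $\partial_vW_n$ is evaluated on $B'$, and $\perp$ denotes projection to $v^\perp$.

In the first case this slope has norm less than $\theta_j$, because $\varepsilon_j=o(\theta_j)$. In the second case its squared norm is at most
$$\theta_j^2+2\varepsilon_j\theta_j\big(\operatorname{Re}\omega(\partial_vW_n)+o(1)\big)<\theta_j^2 .$$
So the statement holds for these discs, a contradiction. ∎

## 6. A postcritical curve with an irrational direction

A holomorphic map $\psi:\mathbb D\to\mathbb C^k$ is a *limit disc* if, along a subsequence, $\pi\circ\psi$ is a locally uniform limit of holomorphic maps $\mathbb D\to\mathbb P^k$ with images in $PC(f_j)$.

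**Proposition 6.** *Some limit disc has an irrational tangent vector.*

Throughout this section we assume the contrary. This assumption passes to subsequences, and it implies:

**(F)** A connected smooth piece of hypersurface, all of whose small holomorphic discs are limit discs, lies in a hyperplane.

Indeed, its tangent hyperplanes belong to a countable set, so they are constant.

We will show that (F) forces some critical values to be displaced from a mirror by a constant amount. We then send a second postcritical hypersurface obliquely across that mirror, and show that its image cannot be flat.

### 6.1. Three local lemmas

The first is the classical Bautin ideal argument.

**Lemma 7.** *Let $s_j\to0$ in $\mathbb C^N$. Let $g_\iota(s,y)$ be countably many functions, each holomorphic near $\{0\}\times\Omega_\iota$ for a domain $\Omega_\iota$. After extraction there are $\rho_j\ge0$ such that each $g_\iota(s_j,\cdot)$ is locally uniformly $O(\rho_j)$. Moreover, either all $\rho_j$ vanish, or all are positive and the functions $g_\iota(s_j,\cdot)/\rho_j$ converge, with at least one non-zero limit.*

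*Proof.* The Taylor coefficients in $y$ of all the $g_\iota$, at all points, generate an ideal of $\mathbb C\{s\}$. Finitely many of them, $\beta_1,\dots,\beta_q$, already generate it. By Krull's intersection theorem, each germ of each $g_\iota$ is a combination of the $\beta_i$ with holomorphic coefficients. Take $\rho_j=\max_i|\beta_i(s_j)|$ and apply Montel's theorem. ∎

**Lemma 8.** *Let $g(s,z)$ be a holomorphic germ with $g(0,\cdot)\not\equiv0$, and let $s_j\to0$. After extraction, a dense open part of $\{g(0,\cdot)=0\}$ is locally a limit of holomorphic graphs contained in $\{g(s_j,\cdot)=0\}$.*

*Proof.* We may take $g$ to be a Weierstrass polynomial, with roots $\zeta_i(s,y)$. Put
$$D_m=\sum_{|I|=m}\ \prod_{i<i'\in I}(\zeta_i-\zeta_{i'})^2 .$$
After extraction, the largest $m$ with $D_m(s_j,\cdot)\not\equiv0$ is independent of $j$. Where $D_m(s_j,\cdot)\neq0$ there are exactly $m$ distinct roots, so they are locally holomorphic. By Lemma 7, outside a fixed proper analytic subset, every $y$ has a neighbourhood on which $D_m(s_j,\cdot)$ has no zero for large $j$. ∎

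Let $\Theta_0(u,y)=(u^e,y)$, with target coordinates $(w,y)$. For $\Theta$ close to $\Theta_0$ near a point $(0,y_0)$, use $(u,y\circ\Theta)$ as source coordinates. Then $\Theta=(\varphi(u,y),y)$.

Let $CV(\Theta;y)$ be the multiset of the $e-1$ critical values of $\varphi(\cdot,y)$. It is the slice over $y$ of the *critical value divisor*, the direct image of the critical divisor. Its symmetric functions are holomorphic in $y$ and in any holomorphic parameters.

For multisets, $S'-S$ denotes the multiset of all differences, and $S=0$ means that all elements vanish.

**Lemma 9.** *Let $\Theta_j=\Theta_0+\eta_j(\dot\Theta+o(1))$, with $0<\eta_j\le\rho_j\to0$. Suppose that $CV(\Theta_j;y)$ has diameter $O(\rho_j^e)$, locally uniformly.*

*(a) If $b_j(y)\in CV(\Theta_j;y)$ is holomorphic, then a subsequence of $\rho_j^{-e}\big(\varphi_j(\rho_ju,y)-b_j(y)\big)$ converges to a monic polynomial of degree $e$ in $u$.*

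*(b) If $\rho_j=\eta_j$, there is a holomorphic function $b$ such that all the critical values are $\eta_j(b(y)+o(1))$, and the polar part of $(d\Theta_0)^{-1}\dot\Theta$ is $\dfrac{b(y)}{e\,u^{e-1}}\,\partial_u$.*

*Proof.* Write
$$\partial_u\varphi_j=e\,(1+O(\eta_j))\prod_i(u-u_i),\qquad \sum_i u_i=O(\eta_j).$$
We claim that $u_i=O(\rho_j)$ locally uniformly. Otherwise rescale by $\max|u_i|$ at suitable points $y_j$. In the limit we get a monic polynomial with a single critical value, whose critical points have sum zero and are not all zero. This is impossible, since a polynomial with a single critical value has a single critical point. The claim follows, and (a) follows by integration.

In case (b), let $\dot\varphi$ be the first component of $\dot\Theta$. The product above equals $u^{e-1}-(\sum u_i)u^{e-2}+O(\eta_j^2)$. So $u^{e-2}$ divides $\partial_u\dot\varphi$, that is, $\dot\varphi=b(y)+O(u^{e-1})$. Both assertions follow, since $u_i^e=o(\eta_j)$. ∎

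### 6.2. The scale at which critical values separate

Let $M$ be a periodic mirror, and fix $x_M\in M$. For $f$ near $L$ and $t=t(f)$, use the source coordinates
$$z=y+u\nu_M+(h_tx_M-x_M),\qquad(u,y)\in\mathbb C\times M .$$
Near the image of a point of $M^\circ$, take the coordinates $(w,y)$ on $\mathbb P^k$ in which $\pi_t=\Theta_0$.

For $\lambda\in\Lambda$, let $\Theta_f^\lambda$ be the map $z\mapsto\Psi_f(z+h_t\lambda)$ in these coordinates. Then
$$\Theta_j^\lambda=\Theta_0+\varepsilon_j(\dot\Theta^\lambda+o(1)),\qquad(d\Theta_0)^{-1}\dot\Theta^\lambda=Y(\cdot+\lambda).$$
Put $V_M^\lambda(f;y)=CV(\Theta_f^\lambda;y)$. If $a^{-n}M$ is not a mirror, then
$$V_M^\mu=V_M^0\qquad\text{for }\mu\in a^n\Lambda. \tag{5}$$
Indeed, by (M2) both sides describe the critical values of $f^n$ restricted to a neighbourhood of $\pi(a^{-n}y)$.

For all periodic $M$, all $\lambda$ and $1\le l\le(e-1)^2$, consider the $l$-th power sum of $V_M^\lambda-V_M^0$. It is holomorphic near $\{L\}\times M^\circ$ and vanishes for $f=L$. Raise it to the power $Q/(el)$, where $Q$ is a common multiple of all the numbers $el$. Lemma 7 gives numbers $r_j=\rho_j^{1/Q}\to0$ such that
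$$V_M^\lambda(f_j;y)-V_M^0(f_j;y)=O(r_j^e)$$
locally uniformly on $M^\circ$. We claim that
$$\varepsilon_j=o(r_j). \tag{6}$$
Otherwise $r_j=O(\varepsilon_j)$ along a subsequence. Lemma 9(b) then applies to $\Theta_j^0$ and $\Theta_j^\lambda$, with the same function $b$. So no $c_\lambda$ has a pole along a periodic mirror. By (3) and (M3), this contradicts Lemma 3.

In particular $r_j>0$. After extraction we have limits
$$\Delta_{M,\lambda}(y)=\lim_j r_j^{-e}\big(V_M^\lambda(f_j;y)-V_M^0(f_j;y)\big),\qquad y\in M^\circ,$$
and by Lemma 7 *they are not all identically zero*.

These limits transform naturally.

**(N)** Suppose we apply to both divisors local biholomorphisms converging to $(w,y)\mapsto(\beta w,\gamma(y))$. Then the limit $\Delta$ is replaced by $\Delta'$, where $\Delta'(\gamma(y))=\beta\Delta(y)$.

To see this, let $w=b_j(y)$ be the fibrewise mean of the first divisor, and let $w=b_j'(y)$ be the image of this graph. Use the fibre coordinates $\hat w=(w-b_j)/r_j^e$ in the source and $(w-b_j')/r_j^e$ in the target. The divisors are then bounded, and the biholomorphisms converge to $(\hat w,y)\mapsto(\beta\hat w,\gamma(y))$.

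Applying (N) to the maps $f_j$ gives
$$\Delta_{aM,a\lambda}(ay)=a^e\Delta_{M,\lambda}(y)\qquad\text{if }ay\in(aM)^\circ. \tag{7}$$
By (5) for $M$ and $M+\lambda$, the function $\Delta_{M,\lambda}$ is periodic under the lattice $a^n\Lambda\cap\vec M$ for large $n$.

### 6.3. Rescaling at periodic points

Let $p$ be periodic, with $n,\alpha,\sigma,\chi_j,N_j$ as in Lemma 1. Near $0$ put
$$\Pi_j^p(z)=\chi_j^{-1}\Psi_j(h_jp+z)=\sigma(z)+O(\varepsilon_j).$$
For any map $\Pi$ write $\Pi[\tau](z)=\delta_{1/\tau}\Pi(\tau z)$.

A positive sequence $\rho_j\to0$ is a *scale for $p$* if $\varepsilon_j=o(\rho_j)$ and $\Pi_j^p[\rho_j]$ converges locally uniformly. The $i$-th component of the limit $\Pi$ is then $\sigma_i$ plus a polynomial of degree at most $d_i-2$. So $\Pi$ is finite, and $\Pi[\tau]\to\sigma$ as $\tau\to\infty$.

Call $y_0\in\vec M$ *generic* if it is transverse to all mirrors not parallel to $M$. If $p\in M$ and $y_0$ is generic, we use coordinates near $y_0$ and $\sigma(y_0)$ in which $z=y+u\nu_M$ and $\sigma=\Theta_0$.

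**Lemma 10.** *Let $(\rho_j)$ be a scale for $p$, with limit $\Pi$.*

*(a) Let $\Sigma$ be an irreducible algebraic hypersurface. Suppose an open piece of it is a limit of graphs $\Sigma_j$ with $\Psi_j(h_jp+\rho_j\Sigma_j)\subset PC(f_j)$. Then $\sigma^{-1}(\Pi(\Sigma))$ is a finite union of hyperplanes.*

*(b) For each mirror $M\ni p$ there is a multiset $S(M,p)$ such that*
$$CV(\Pi[\tau];y)=\tau^{-e}S(M,p)$$
*for $y$ near any given generic $y_0\in\vec M$ and $|\tau|$ large.*

*(c) If $S(M,p)=0$ for all $M\ni p$, then $\Pi=\sigma$.*

*(d) The sequence $(\rho_j)$ is also a scale for $\alpha p$, and $S(\alpha M,\alpha p)=\alpha^eS(M,p)$.*

*Proof.* (a) After extraction, choose $m_j$ with $\alpha^{m_j}\rho_j\to c\ne0$. Then $m_j=O(\log(1/\varepsilon_j))$, so (1) gives
$$f_j^{nm_j}\Psi_j(h_jp+\rho_jz)=\chi_jN_j^{m_j}\delta_{\rho_j}\Pi_j^p[\rho_j](z)\longrightarrow\chi_L\delta_c\Pi(z).$$
Let $\psi$ be a small disc in $\sigma^{-1}(\Pi(\Sigma))$, near a general point lying over the given piece. Then $\sigma\psi=\Pi\tilde\psi$ for a disc $\tilde\psi$ in $\Sigma$, which is a limit of discs in $\Sigma_j$. Since $\chi_L\delta_c\sigma\psi=\pi(p+c\psi)$, the disc $p+c\psi$ is a limit disc. By (F), each component of $\sigma^{-1}(\Pi(\Sigma))$ is a hyperplane.

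(b) The maps $\Pi_j^p[\rho_j]$ belong to a holomorphic family, whose parameters are $f$, $\rho$, and the finitely many rescaled coefficients of degree less than $d_i$. These parameters converge. By Lemma 8, part (a) applies to each component of the critical set of $\Pi$. So the preimage under $\sigma$ of the critical values of $\Pi$ is a finite union of hyperplanes.

It follows that $\{(u,y):u^e\in CV(\Pi[\tau];y)\}$ is a union of graphs $u=\ell(y)+c/\tau$, where $\ell$ is linear and $(\ell,c)$ belongs to a fixed finite list. This set tends to $\{u=0\}$ as $\tau\to\infty$, so only $\ell=0$ occurs for large $|\tau|$. Thus $\tau^eCV(\Pi[\tau];y)$ takes finitely many values. It is constant, by continuity and the connectedness of the set of generic vectors.

(c) Otherwise $\Pi[\tau]=\sigma+\tau^{-m}(R+o(1))$, with $m\ge2$ and $R\ne0$. By Lemma 9(b), the rational vector field $(d\sigma)^{-1}R$ has no poles. But it is homogeneous of degree $1-m<0$, a contradiction.

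(d) Since $\varepsilon_j=o(\rho_j)$, we have
$$A_j^n(h_jp+\rho_jz)=h_j(\alpha p)+\rho_j(\alpha z+o(1)).$$
The functional equations then show that $\Pi_j^{\alpha p}[\rho_j]\to\Pi[1/\alpha]$. ∎

**Lemma 11.** *After extraction, $(r_j)$ is a scale for every periodic point. With $S$ defined by this scale, each $\Delta_{M,\lambda}$ is constant, and for every periodic $p\in M$,*
$$\Delta_{M,\lambda}=S(M+\lambda,p+\lambda)-S(M,p). \tag{8}$$

*Proof.* Suppose first that $(\rho_j)$ is a scale for both $p$ and $p+\lambda$. Take a mirror $M\ni p$ and a small generic $y_0\in\vec M$. For a large constant $R$, the maps $\Pi_j^p[\tau]$ and $\Pi_j^{p+\lambda}[\tau]$ are uniformly close to $\sigma$ near $y_0$ on the whole annulus $R\rho_j\le|\tau|\le1$.

So the $l$-th power sum $g_j(\tau)$ of
$$\tau^e\Big(CV(\Pi_j^{p+\lambda}[\tau];y_0)-CV(\Pi_j^p[\tau];y_0)\Big)$$
is holomorphic on this annulus. We have two asymptotic formulas.

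* On the inner circle, $g_j=\rho_j^{el}(g^{\rm in}+o(1))$. Here the constant $g^{\rm in}$ is the $l$-th power sum of $S(M+\lambda,p+\lambda)-S(M,p)$.
* On compact subsets of $0<|\tau|\le1$, $g_j=r_j^{el}(g^{\rm out}(\tau)+o(1))$. Here $g^{\rm out}(\tau)$ is the $l$-th power sum of $\Delta_{M,\lambda}(p+\tau y_0)$.

The first is Lemma 10(b). The second is (N), for the changes of chart $\chi_j\delta_\tau$. Also, $g_j$ has the same mean on the two boundary circles.

Suppose that $\Pi_j^p[r_j]$ is unbounded. Let $\rho_j$ be the maximum of $|c_{i\beta}|^{1/(d_i-|\beta|)}$ over $|\beta|<d_i$, where $c_{i\beta}$ is the coefficient of $z^\beta$ in the $i$-th component of $\Pi_j^p$. Along a subsequence $\rho_j/r_j\to\infty$, and $(\rho_j)$ is a scale for $p$ with limit $\Pi\neq\sigma$.

Take $\lambda=\alpha p-p$, as allowed by Lemma 10(d). Comparing means gives $g^{\rm in}=0$ for every $l$. So $\alpha^eS(M,p)-S(M,p)=0$, and hence $S(M,p)=0$, for all $M\ni p$. This contradicts Lemma 10(c). A diagonal extraction now makes $(r_j)$ a scale for all periodic points.

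Take $\rho_j=r_j$. By the maximum principle, $g^{\rm out}$ is bounded near $0$. Comparing means gives $g^{\rm out}(0)=g^{\rm in}$. So (8) will follow once $\Delta_{M,\lambda}$ is shown to be constant.

Let $g$ be a power sum of $\Delta_{M,\lambda}$. It is holomorphic on $M^\circ$. By the preceding paragraph and (7), $g(x+\tau y_0)$ is bounded as $\tau\to0$, for every rational $x\in M$.

Let $x$ range over the smooth part of $M\setminus M^\circ$. The negative Laurent coefficients of $\tau\mapsto g(x+\tau y_0)$ are holomorphic in $x$ and vanish at rational points. By (M4) they vanish identically. Thus $g$ extends across a set whose complement in $M$ has codimension at least two, and hence to all of $M$. It is periodic under a lattice, so it is constant. ∎

Call a periodic mirror $M$ *active* if $S(M,p)\ne0$ for some periodic $p\in M$. Active mirrors exist by (8), since some $\Delta_{M,\lambda}$ is non-zero.

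**Lemma 12.** *Let $M$ be active. Then $S(M,p)\neq0$ for every periodic $p\in M$. Moreover, for some $n\ge1$, all the mirrors $a^{mn}M$ with $m\ge0$ and $M+\mu$ with $\mu\in a^n\Lambda$ are active.*

*Proof.* Let $b(M,p)$ be the mean of $S(M,p)$, and $\beta(M,\lambda)$ the mean of $\Delta_{M,\lambda}$. By (8),
$$\beta(M,\lambda+\mu)=\beta(M,\lambda)+\beta(M+\lambda,\mu).$$
So $\beta(M,\cdot)$ is additive on $\Lambda\cap\vec M$. By (5) it vanishes on a subgroup of finite index, hence on the whole group. It follows that $\beta(M,\lambda)$ depends only on the mirrors $M$ and $M+\lambda$.

If $n$ is a multiple of the period of $p$, Lemma 10(d) gives
$$(a^{ne}-1)\,b(M,p)=\beta(M,a^np-p).$$
The right side depends only on $M$ and $a^nM$. Taking a common period of two points shows that $b(M,p)$ is independent of $p$. So is $S(M,p)-S(M,p)=\Delta_{M,0}$. This proves the first assertion.

The assertion about $a^{mn}M$ follows from Lemma 10(d). Finally, let $\mu$ be as in (5), and put $S=S(M,p)$. Then $S(M+\mu,p+\mu)-S=S-S$. If $M+\mu$ were not active, we would have $-S=S-S$ as sets. Comparing diameters, $S$ would be a single point, and then $S=0$. ∎

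### 6.4. Postcritical hypersurfaces leave every mirror

The next lemma is the main use of the hypothesis that the $f_j$ are critically wandering.

**Lemma 13.** *Let $M$ be a periodic mirror. After extraction, there is a non-empty open set $O\subset M^\circ$ with the following property. For each $x\in O$ there are arbitrarily large $c\in\mathbb C$ such that the hyperplane $\vec M+c\nu_M$ is a limit of graphs $\Sigma_j$ with*
$$\Psi_j(h_jx+r_j\Sigma_j)\subset PC(f_j).$$

*Proof.* By Lemma 8 there are a small ball $B\Subset M^\circ$ and holomorphic functions $b_j(y)\in V_M^0(f_j;y)$ on $B$.

Let $n$ be a large multiple of the period of $M$. There are $q\ge c_0|a|^{2n(k-1)}$ vectors $\lambda_i\in\Lambda$ with $a^{-n}(B+\lambda_i)\subset\frac13B$, where $c_0>0$ is independent of $n$. These sets have disjoint closures. Fix $n$ so large that $q>(2|a|^n)^{2k-4}$.

The maps
$$(w,y)\mapsto\big(a^{-ne}w,\ a^{-n}(y+\lambda_i)\big)$$
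are inverse branches of $L^n$ on a thin tube over $B$. They persist as contracting inverse branches $g_i$ of $f_j^n$.

For a small holomorphic function $\psi$ on $B$, the preimage under $g_i$ of the graph $w=\psi(y)$ is the graph of a function $T_i\psi$ on $B$. The implicit function theorem gives
$$\|T_i\psi-T_ib_j\|_B\le C\|\psi-b_j\|_{\frac12B}.$$
Moreover $T_ib_j(y)\in V_M^{\lambda_i}(f_j;y)$, so $\|T_ib_j-b_j\|_B\le Cr_j^e$. Here $C$ is independent of $j$.

Fix an integer $\kappa\ge1$ and let $j$ be large. Suppose that all the functions $T_{i_m}\cdots T_{i_1}b_j$ stay within $\kappa r_j^e$ of $b_j$. Then the limit set $\mathcal C$ of the system $(g_i)$ lies in the graph of $b_j$, hence in some $PC_N(f_j)$.

On $\mathcal C$ the maps $g_i$ have disjoint images, and they multiply $y$-distances by at least $(2|a|^n)^{-1}$. So
$$\dim_H\mathcal C\ge\frac{\log q}{\log(2|a|^n)}>2k-4 .$$
The Zariski closure of $\mathcal C$ is therefore an $f_j^n$-invariant subset of $PC_N(f_j)$ of dimension $k-1$. It contains a periodic hypersurface, which is excluded.

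Take a shortest word that violates the bound, and remove the last operator applied. We obtain a function $\psi_{j,\kappa}$ with graph in $PC(f_j)$, such that
$$\|\psi_{j,\kappa}-b_j\|_B\le\kappa r_j^e,\qquad\|\psi_{j,\kappa}-b_j\|_{\frac12B}\ge(\kappa/C-1)\,r_j^e .$$
Extract so that $r_j^{-e}(\psi_{j,\kappa}-b_j)\to\hat\psi_\kappa$ for every $\kappa$. Along a sequence $\kappa\to\infty$, the functions $\hat\psi_\kappa/\kappa$ converge to a holomorphic function which is not identically zero. Let $O$ be the set where it does not vanish.

Write $\Theta_j^0=(\varphi_j,y)$. By Lemma 9(a), we may assume that $r_j^{-e}(\varphi_j(r_ju,y)-b_j(y))$ converges to a monic polynomial $\hat\varphi(u,y)$.

For $x\in O$ and large $\kappa$ in our sequence, the equation $\hat\varphi(u,x)=\hat\psi_\kappa(x)$ has a simple root $c_\kappa$, and $c_\kappa\to\infty$. Near $y=x$, the preimage of the graph of $\psi_{j,\kappa}$ thus contains a graph $u=r_jU_j(y)$, where $U_j$ converges and $U_j(x)\to c_\kappa$. Rescaled by $1/r_j$ about $h_jx$, these graphs converge to $\vec M+c_\kappa\nu_M$. ∎

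### 6.5. Proof of Proposition 6

Take an active mirror $M$. By (M1) and (M3), there is a periodic mirror $M_0$ neither parallel nor orthogonal to $M$. Let $O\subset M_0^\circ$ be given by Lemma 13.

For large $N$, the set $a^NO$ meets one of the active translates of $M$ given by Lemma 12. By (M4) there is a rational $x\in O$ such that $a^Nx$ lies on this translate. Increase $N$ by a suitable large multiple of a period, using Lemma 12 again. Then $p=a^Nx$ is periodic and lies on an active mirror parallel to $M$. Rename this mirror $M$. By Lemma 12, $S(M,p)\neq0$.

Let $\Pi=\lim\Pi_j^p[r_j]$ and $H=\vec M_0+\nu_{M_0}$. By (6),
$$A_j^N(h_jx+r_jz)=h_jp+r_j(a^Nz+o(1)).$$
So Lemmas 13 and 10(a) give arbitrarily large $\tau$ for which $\sigma^{-1}(\Pi[\tau](H))$ is a finite union of hyperplanes.

Choose a generic $y_0\in\vec M\cap H$, and write $\Pi[\tau]=(\varphi_\tau(u,y),y)$ near $y_0$. In these source coordinates $H$ is a graph $u=\ell_\tau(y)$, because $M_0$ is not orthogonal to $M$. As $\tau\to\infty$, the function $\ell_\tau$ tends to an affine function $\ell$ with $\ell(y_0)=0$. This limit is non-constant, because $M_0$ is not parallel to $M$.

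The image of this piece of $H$ is the graph of
$$\psi_\tau(y)=\varphi_\tau(\ell_\tau(y),y),$$
and $\psi_\tau\to\ell^e$. The hypersurface $\{u^e=\psi_\tau(y)\}$ lies in a finite union of hyperplanes. So $\psi_\tau$ is the $e$-th power of a non-constant affine function. In particular, *$\psi_\tau$ has no non-zero critical value*.

On the other hand, by Lemma 10(b), $\varphi_\tau$ is constant on each irreducible component of $\{\partial_u\varphi_\tau=0\}$ over a fixed small ball about $y_0$. On one component $Z$ this constant is some $c\ne0$.

At a general point, $Z$ is a graph over $y$. There $d\varphi_\tau$ vanishes both along $Z$ and on $\partial_u$. Hence $d\varphi_\tau=0$ at every point of $Z$.

For large $\tau$, the holomorphic function
$$y\longmapsto\prod_{(u,y)\in Z}(\ell_\tau(y)-u)$$
is close to a positive power of $\ell$, so it has a zero. At this zero $d\psi_\tau=0$ and $\psi_\tau=c\neq0$. This contradiction proves Proposition 6. ∎

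## 7. Proof of Proposition 2

Suppose the proposition is false. Then there are critically wandering maps $f_j\to L$ and compact sets $K_j$ exhausting $\mathbb P^k\setminus P$ such that no point of $PC(f_j)$ has its orbit in $K_j$.

By Proposition 6, after extraction there is a limit disc $\psi$ tangent at some point to an irrational unit vector $v$. Let $r_*$, $\theta$ and $K$ be given for $v$ by §5.

Every $a^n\psi$ is a limit disc along the same subsequence. Near the point of tangency, its image is arbitrarily close to a flat unit disc of direction $v$ when $n$ is large. So for some $n$ it contains a graph of slope less than $\theta/2$, over a closed disc of radius $2r_*$, disjoint from $\mathcal H$.

Lift the approximating postcritical discs by $\pi_j$. For large $j$ we obtain $\theta$-discs $\mathcal D_j$ with $\pi_j(\mathcal D_j)\subset PC(f_j)$. By Proposition 5, some point of $PC(f_j)$ has its orbit in $K$. Since $K\subset K_j$ for large $j$, this is a contradiction.

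This proves Proposition 2, and with it Theorems B and A. ∎
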